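\documentclass{amsart}

\usepackage{amssymb, amsmath}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\F}{{\mathcal F}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\Vert}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\wh}{\widehat}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Fourier type $2$ and Hilbert space factorization]
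{Factoring operators of Fourier type $2$ through Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an operator between complex Banach spaces has Fourier type $2$
with respect to some (every) infinite locally compact abelian group if and only
if it factors through a Hilbert space, and that the two ideal norms are equal.
This settles the problem of extending Kwapie\'n's theorem from spaces to
operators. In particular, the norm of the Fourier transform on $L^2(\R;E)$ is
exactly the Banach--Mazur distance from $E$ to a Hilbert space.
\end{abstract}


\maketitle

\section{Introduction}

Let $G$ be a locally compact abelian group, with the Haar measures on $G$ and on
its dual $\wh G$ normalized so that the Fourier transform $f\mapsto \wh f$ is
unitary. For a bounded operator $T:E\to F$ between complex Banach spaces, let
$\varphi_G(T)\in[0,\infty]$ be the least constant $C$ such that
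$$ \n T\wh f\,\n_{L^2(\wh G;F)}\le C\n f\n_{L^2(G;E)},\qquad f\in L^2(G)\otimes E.$$
When it is finite, $T$ is said to have {\em Fourier type $2$} with respect to
$G$. By Plancherel's theorem, operators which factor through a Hilbert space
have this property. Our main result says that there are no others. The
factorization norm $\gamma_2$ is defined in Subsection \ref{subsec:fact}.

\begin{theorem}\label{thm:main}
Let $G$ be an infinite locally compact abelian group. An operator $T:E\to F$ has
Fourier type $2$ with respect to $G$ if and only if it factors through a Hilbert
space. Moreover,
$$\varphi_G(T)=\gamma_2(T).$$
\end{theorem}

For identity operators and the classical groups $\R$, $\T$ and $\Z$, the first
assertion is a well-known theorem of Kwapie\'n \cite{Kw}. His argument uses the
hypothesis twice, once to obtain type $2$ and once to obtain cotype $2$. It
therefore shows that a {\em product of two} operators of Fourier type $2$
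factors through a Hilbert space, and it bounds the distance from $E$ to a
Hilbert space in terms of the {\em square} of $\varphi_G(I_E)$.

Whether a single operator of Fourier type $2$ factors through a Hilbert space
has remained an open problem; see Pietsch and Wenzel \cite{PW} and Hinrichs
\cite{Hi}. The closest earlier result known to us pointed towards a negative
answer. Hinrichs \cite{Hi} proved that the ideal norms defined by the Fourier
matrix of order $n$ and by all unitary matrices of order $n$ are not equivalent
uniformly in $n$, and likewise for the Walsh matrices. This is compatible with
Theorem \ref{thm:main}, since we shall simulate a unitary matrix by a Fourier
matrix of far larger order. Concerning the dependence on the group, Hinrichs and
Piotrowski \cite{HP} showed that Fourier type $2$ for the classical groups
implies Fourier type $2$ for every $G$. Theorem \ref{thm:main} gives the
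converse for every infinite $G$. In particular, Walsh type $2$ and Fourier type
$2$ are the same property of operators.

Our test functions resemble those in the work of Kalton, van Neerven, Veraar and Weis
\cite{KNVW}. There a vector-valued function is regarded as an operator on $L^2$,
which may be expanded in an orthonormal system adapted to space or in one
adapted to frequency. The geometry of $E$ is then read off from test functions
$\sum_k\psi_k\otimes x_k$, where the $\psi_k$ are orthonormal and have disjoint
spectra. We shall construct test functions which, up to a small error, have two
such expansions at once. One is disjoint in space, the other is disjoint in
frequency, and their coefficients are related by a prescribed unitary matrix.
Call functions {\em disjoint} if the product of any two of them vanishes almost
everywhere.

\begin{theorem}\label{thm:scalar}
Let $G$ be an infinite locally compact abelian group, let $U=(u_{jk})$ be a
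unitary $n\times n$ matrix and let $\e>0$. There exist unit vectors
$\phi_1,\dots,\phi_n$ and $\psi_1,\dots,\psi_n$ in $L^2(G)$ such that the
$\phi_j$ are disjoint, the $\wh{\psi_k}$ are disjoint, and
\begin{equation}\label{eq:close}
\Big\n \phi_j-\sum_{k=1}^n u_{jk}\psi_k\Big\n_2<\e,\qquad j=1,\dots,n.
\end{equation}
\end{theorem}

The proof passes through finite $p$-groups. We first show that any two
orthonormal bases can be approximated by eigenfunctions of two abelian groups of
permutations which together generate a $p$-group. This step is a relative of the
theorem of Lubotzky and Shalom \cite{LS} that the representations with finite
image are dense in the unitary dual of a free group. We then show that every
such pair of actions is a quotient of a pair of nonlinear shears, the maps known
in cryptography as Feistel rounds. Here we use Magnus' method of expanding group
elements in noncommuting variables \cite{Ma}. The step was suggested by a fact
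from the theory of splitting methods: a general kinetic energy and a general
potential energy generate a free Lie algebra; see McLachlan \cite{McL}. None of
these results is assumed below.

As an application we show that the best constant in the Menshov--Rademacher
maximal inequality does not decrease if general orthogonal functions are
replaced by trigonometric, or Walsh, polynomials with disjoint spectra.

\medskip
All Banach spaces are complex. The letter $p$ always denotes a prime, and $\Fp$
is the field with $p$ elements. Matrices carry the operator norm. On a finite
abelian group and on its dual we use counting measure and the unitary
normalization of the Fourier transform.

\subsection{Factorization through Hilbert spaces}\label{subsec:fact}
For an operator $T:E\to F$ one puts $\gamma_2(T):=\inf\n T_2\n\,\n T_1\n$, where
the infimum is over all Hilbert spaces $\calH$ and all factorizations $T=T_2T_1$
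with $T_1:E\to\calH$ and $T_2:\calH\to F$. If there are none,
$\gamma_2(T):=\infty$. The Fourier transform is isometric on $L^2(G;\calH)$, and
so
\begin{equation}\label{eq:easy}
\varphi_G(T)\le\gamma_2(T).
\end{equation}

We shall use the following classical criterion, which goes back to Lindenstrauss
and Pe\l czy\'nski \cite{LP} and Kwapie\'n \cite{Kw}; see \cite[Theorem 2.4]{Pi}.
One has $\gamma_2(T)\le C$ if and only if
\begin{equation}\label{eq:criterion}
\sum_{k=1}^n\Big\n\sum_{j=1}^n u_{jk}Tx_j\Big\n^2\le C^2\sum_{j=1}^n\n x_j\n^2
\end{equation}
for all $n\ge1$, all unitary $n\times n$ matrices $(u_{jk})$ and all
$x_1,\dots,x_n\in E$.

\subsection{Test functions}
The link between our two theorems is the following estimate.

\begin{lemma}\label{lem:test}
Let $\phi_j$ and $\psi_k$ be as in Theorem \ref{thm:scalar}, and suppose that
$\varphi_G(T)<\infty$. Then for all $x_1,\dots,x_n\in E$,
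$$\Big(\sum_{k=1}^n\Big\n\sum_{j=1}^n u_{jk}Tx_j\Big\n^2\Big)^{\frac12}
\le\varphi_G(T)\Big(\sum_{j=1}^n\n x_j\n^2\Big)^{\frac12}+\e\sum_{j=1}^n\n Tx_j\n.$$
\end{lemma}

\begin{proof}
Put
$$ f:=\sum_{j=1}^n\phi_j\otimes x_j,\qquad
f':=\sum_{k=1}^n\psi_k\otimes\sum_{j=1}^n u_{jk}x_j.$$
Since the $\phi_j$ are disjoint unit vectors,
$\n f\n_{L^2(G;E)}^2=\sum_j\n x_j\n^2$. Since the $\wh{\psi_k}$ are disjoint
unit vectors, the left-hand side of the assertion equals
$\n T\wh{f'}\n_{L^2(\wh G;F)}$. Finally,
$f-f'=\sum_j(\phi_j-\sum_ku_{jk}\psi_k)\otimes x_j$, so \eqref{eq:close} and the
scalar Plancherel theorem give
$\n T\wh f-T\wh{f'}\n_{L^2(\wh G;F)}\le\e\sum_j\n Tx_j\n$.
\end{proof}

\subsection{Pairs of actions}\label{subsec:actions}
Let $V=\Fp^r$ with $r\ge1$. By a {\em $p$-system} we mean a nonempty finite set
$\Omega$ with two actions $\sigma_1,\sigma_2$ of the additive group $V$, such
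that the permutations $\sigma_1(g)$ and $\sigma_2(g)$, $g\in V$, together
generate a $p$-group. The two actions need not commute. The expectation $\E$ and
the space $L^2(\Omega)$ refer to the uniform probability on $\Omega$.

Next let $A$ and $B$ be finite-dimensional vector spaces over $\Fp$, and let
$$h_1:A\to\Hom(V,B),\qquad h_2:B\to\Hom(V,A)$$
be arbitrary maps, not necessarily linear. The formulas
\begin{equation}\label{eq:shear}
\tau_1(g)(a,b):=(a,\,b+h_1(a)g),\qquad \tau_2(g)(a,b):=(a+h_2(b)g,\,b)
\end{equation}
define two actions of $V$ on $A\times B$, which we call a {\em pair of shears}.

\section{Results for the groups $\Fp^N$}\label{sec:finite}

In this section we prove a finite version of Theorem \ref{thm:scalar}.

\begin{proposition}\label{prop:finite}
For every prime $p$, every unitary $n\times n$ matrix $U$ and every $\e>0$ there
is an $N$ such that the conclusion of Theorem \ref{thm:scalar} holds with
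$G=\Fp^N$.
\end{proposition}

Fix $p$, $U$ and $\e$. Choose $r\ge1$ with $p^r\ge n$, and let
$\chi_1,\dots,\chi_n$ be distinct characters of $V=\Fp^r$. We need one analytic
and one algebraic lemma.

\begin{lemma}\label{lem:approx}
There exist a $p$-system $\Omega$ and unit vectors $\phi_1,\dots,\phi_n$ and
$\psi_1,\dots,\psi_n$ in $L^2(\Omega)$ which satisfy \eqref{eq:close} and
\begin{equation}\label{eq:eigen}
\phi_j\circ\sigma_1(g)=\chi_j(g)\phi_j,\qquad
\psi_j\circ\sigma_2(g)=\chi_j(g)\psi_j
\end{equation}
for all $g\in V$ and $j=1,\dots,n$.
\end{lemma}

\begin{proof}
Let $D(g)$ be the diagonal matrix with entries $\chi_1(g),\dots,\chi_n(g)$. A
{\em framing} of a $p$-system $\Omega$ is a pair of maps $w_1,w_2$ from $\Omega$
into the unitary $n\times n$ matrices such that
$$ w_c(\sigma_c(g)\omega)=D(g)w_c(\omega),\qquad c=1,2,\ g\in V,\ \omega\in\Omega.$$
Its {\em mean} is the matrix $M:=\E\, w_1w_2^*$, which has norm at most $1$. For
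instance, $\Omega=V$ with both actions given by translation has the framing
$w_1=w_2=D$, with mean $I$. We shall move the mean from $I$ to $U$ in small
steps. Write $U=e^{iX}$ with $X$ Hermitian.

\smallskip
{\em Step 1.} We claim that there is a constant $C$, depending only on $n$ and
$X$, with the following property. Given a framed $p$-system $\Omega$ with mean
$M$ and a number $0<\delta\le1$, there is a framed $p$-system $\Omega'$ whose
mean $M'$ satisfies
\begin{equation}\label{eq:step}
\n M'-e^{i\delta X}M\n\le C\delta^2.
\end{equation}

The orthogonal projections of rank one span the real vector space of Hermitian
matrices. Fix a basis $P_1,\dots,P_d$ consisting of such projections, $d=n^2$,
and write
\begin{equation}\label{eq:expand}
w_1(\omega)^*Xw_1(\omega)=\frac1d\sum_{s=1}^d t_s(\omega)P_s
\end{equation}
with real coefficients. The left-hand side has norm $\n X\n$, so
$|t_s(\omega)|\le C_0$ with $C_0$ independent of the system and its framing. Let
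$Q$ be a power of $p$ with $2\pi/Q\le\delta^2$, and choose integers
$\theta_s(\omega)$ such that
$|2\pi\theta_s(\omega)/Q-\delta t_s(\omega)|\le\delta^2$. For each $s$,
$$R_s(y):=I+(e^{2\pi iy/Q}-1)P_s$$
defines a unitary representation of $\Z/Q\Z$, and
\begin{equation}\label{eq:taylor}
\big\n R_s(\theta_s(\omega))-I-i\delta t_s(\omega)P_s\big\n
\le\big(1+\tfrac12C_0^2\big)\delta^2.
\end{equation}

On $\Omega':=\Omega\times\{1,\dots,d\}\times\Z/Q\Z$ define two actions of $V$ by
\begin{align*}
\sigma_1'(g)(\omega,s,y)&:=(\sigma_1(g)\omega,\,s,\,y),\\
\sigma_2'(g)(\omega,s,y)&:=\big(\sigma_2(g)\omega,\,s,\,
y+\theta_s(\sigma_2(g)\omega)-\theta_s(\omega)\big).
\end{align*}
The group which they generate maps homomorphically onto the $p$-group generated
by $\sigma_1$ and $\sigma_2$. The kernel consists of maps of the form
$(\omega,s,y)\mapsto(\omega,s,y+\beta(\omega,s))$, so it embeds into a finite
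power of $\Z/Q\Z$. Hence $\Omega'$ is a $p$-system.

The first action preserves $y$ and the second preserves $y-\theta_s(\omega)$.
Therefore
$$ w_1'(\omega,s,y):=w_1(\omega)R_s(y),\qquad
w_2'(\omega,s,y):=w_2(\omega)R_s(y-\theta_s(\omega))$$
is a framing of $\Omega'$. Its mean is
$$ M'=\E\Big(w_1\,\frac1d\sum_{s=1}^dR_s(\theta_s)\,w_2^*\Big),$$
the expectation being taken over $\Omega$. By \eqref{eq:expand} and
\eqref{eq:taylor}, $M'$ lies within distance $(1+\frac12C_0^2)\delta^2$ of
$$\E\big(w_1(I+i\delta w_1^*Xw_1)w_2^*\big)=(I+i\delta X)M.$$
As $\n e^{i\delta X}-I-i\delta X\n\le\frac12\delta^2\n X\n^2$, we obtain
\eqref{eq:step} with $C=1+\frac12C_0^2+\frac12\n X\n^2$.

\smallskip
{\em Step 2.} Start with a framed $p$-system of mean $I$ and apply Step 1
$L$ times with $\delta=1/L$. Since $e^{i\delta X}$ is unitary, the errors add up
to at most $LC\delta^2$. We arrive at a framed $p$-system $\Omega$ whose mean
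satisfies $\n M-U\n\le C/L$.

The set $\Omega\times\{1,\dots,n\}$, with both actions trivial on the second
factor, is again a $p$-system. On it we define
$$\phi_j(\omega,l):=\sqrt n\,w_1(\omega)_{jl},\qquad
\psi_k(\omega,l):=\sqrt n\,w_2(\omega)_{kl}.$$
These functions satisfy \eqref{eq:eigen}. Each of the two families is
orthonormal, and $\E\,\phi_j\overline{\psi_k}=M_{jk}$. Consequently,
$$\Big\n\phi_j-\sum_{k=1}^nu_{jk}\psi_k\Big\n_2^2
=2-2\operatorname{Re}\,(MU^*)_{jj}\le 2\n M-U\n\le\frac{2C}L,$$
which is less than $\e^2$ for large $L$.
\end{proof}

The second lemma lifts an arbitrary $p$-system to a pair of shears.

\begin{lemma}\label{lem:shear}
Let $\Omega$ be a $p$-system. There exist a pair of shears $\tau_1,\tau_2$ on a
space $A\times B$, a nonempty set $S\subseteq A\times B$ invariant under both,
and a map $\pi:S\to\Omega$, all of whose fibres have the same cardinality, such
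that
$$\pi\circ\tau_c(g)=\sigma_c(g)\circ\pi,\qquad c=1,2,\ g\in V.$$
\end{lemma}

\begin{proof}
Let $\Gamma=V_1*V_2$ be the free product of two copies of $V$, with identity
$1$. For $g=(g_1,\dots,g_r)\in V$ and $c\in\{1,2\}$, let $g^{(c)}$ be the copy of
$g$ in $V_c$, and put $\bar c:=3-c$. Let $e_1,\dots,e_r$ be the unit vectors. In
this proof all functions on $\Gamma$ take values in $\Fp$. We call $f$
{\em $V_c$-invariant} if $f(g^{(c)}\alpha)=f(\alpha)$ for all $g\in V$ and
$\alpha\in\Gamma$.

\smallskip
{\em Step 1. Polynomials on $\Gamma$.} Consider the difference operators
$$\Delta_{c,j}f(\alpha):=f(e_j^{(c)}\alpha)-f(\alpha),\qquad c=1,2,\ j=1,\dots,r.$$
For fixed $c$ they commute, and $\Delta_{c,j}^p=0$ because we are in
characteristic $p$. Let $\calP_m$ be the space of functions annihilated by every
product of $m+1$ of these operators. The rule
$\Delta(ff')=(\Delta f)f'+f\Delta f'+(\Delta f)(\Delta f')$ and induction on
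$m+m'$ show that
\begin{equation}\label{eq:leibniz}
\calP_m\cdot\calP_{m'}\subseteq\calP_{m+m'}.
\end{equation}

A {\em letter} is a pair $(c,\mu)$ consisting of a {\em colour} $c\in\{1,2\}$ and
a nonzero multi-index $\mu\in\{0,\dots,p-1\}^r$. We put
$\Delta_c^\mu:=\prod_j\Delta_{c,j}^{\mu_j}$ and $|\mu|:=\sum_j\mu_j$. A
{\em word} is a finite, possibly empty, sequence
$W=((c_1,\mu^1),\dots,(c_l,\mu^l))$ of letters with alternating colours. Its
{\em weight} is $|W|:=|\mu^1|+\dots+|\mu^l|$, and
$\Delta^W:=\Delta_{c_l}^{\mu^l}\cdots\Delta_{c_1}^{\mu^1}$. Let $\calW_m$ be the
finite set of words of weight at most $m$.

Every product of the operators $\Delta_{c,j}$ is either zero or of the form
$\Delta^W$. For $\alpha\in\Gamma$, the translation $f\mapsto f(\alpha\,\cdot)$ is
a product of operators $I+\Delta_{c,j}$. Hence $f(\alpha)$ is a linear
combination of the values $\Delta^Wf(1)$, with coefficients independent of $f$.
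It follows that $f\in\calP_m$ is determined by the values $\Delta^Wf(1)$ with
$W\in\calW_m$, and thus
\begin{equation}\label{eq:dim}
\dim\calP_m\le\#\calW_m.
\end{equation}

\smallskip
{\em Step 2. Primitives.} Let $f$ be $V_c$-invariant and let $1\le j\le r$. There
is a unique function $z=I_{c,j}f$ with $z(1)=0$ and
\begin{equation}\label{eq:primitive}
z(g^{(c)}\alpha)=z(\alpha)+g_jf(\alpha),\qquad z(g^{(\bar c)}\alpha)=z(\alpha)
\end{equation}
for all $g\in V$ and $\alpha\in\Gamma$. Uniqueness is clear. For existence, let
$V_c$ and $V_{\bar c}$ act on $\Gamma\times\Fp$ by
$$(\alpha,y)\mapsto(g^{(c)}\alpha,\,y+g_jf(\alpha))\quad\text{and}\quad
(\alpha,y)\mapsto(g^{(\bar c)}\alpha,\,y),$$
respectively. The first formula defines an action because $f$ is
$V_c$-invariant. The two actions extend to an action of the free product, and we
define $z$ by $\alpha\cdot(1,0)=(\alpha,z(\alpha))$. Each of the difference
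operators maps $z$ to $f$ or to $0$, so $f\in\calP_m$ implies
$I_{c,j}f\in\calP_{m+1}$.

\smallskip
{\em Step 3. A basis of $\calP_m$.} Put $t_{c,j}:=I_{c,j}\one$ and
$t_c:=(t_{c,1},\dots,t_{c,r})$. By recursion we define a function $q_W$ for every
word $W$, in such a way that $q_W$ is $V_{\bar c}$-invariant when $W$ begins with
colour $c$. For the empty word let $q_\emptyset:=\one$. Otherwise let $(c,\mu)$
be the first letter of $W$, let $W'$ be the rest of the word, and let $j=j(W)$ be
the least index with $\mu_j\ne0$. Then $q_{W'}$ is $V_c$-invariant, and we put
$$ z_W:=I_{c,j}q_{W'},\qquad q_W:=z_W\,t_c^{\,\mu-e_j}.$$
Both functions are $V_{\bar c}$-invariant. Note that $t_{c,j}$ is the function
$z_W$ for the one-letter word $W=((c,e_j))$. By Step 2 and \eqref{eq:leibniz} we
have $q_W\in\calP_{|W|}$.

From \eqref{eq:primitive} we obtain
$$ q_W(g^{(c)}\alpha)=\big(z_W(\alpha)+g_jq_{W'}(\alpha)\big)
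\big(t_c(\alpha)+g\big)^{\mu-e_j}.$$
This is a polynomial in $g$ containing only monomials $g^\nu$ with $\nu\le\mu$
coordinatewise, and the coefficient of $g^\mu$ is $q_{W'}(\alpha)$. Therefore
\begin{equation}\label{eq:triangular}
\Delta_c^\mu q_W=\mu!\,q_{W'},\qquad\text{and}\qquad
\Delta_c^\nu q_W=0\ \text{ unless }\nu\le\mu.
\end{equation}
Here $\mu!=\mu_1!\cdots\mu_r!$ is nonzero in $\Fp$, since all $\mu_i<p$.

We claim that the $q_W$ are linearly independent. If not, choose a nonempty
finite relation $\sum_W\lambda_Wq_W=0$ with all $\lambda_W\neq0$, whose longest
word is as short as possible. It involves a nonempty word. Among the first
letters of the words involved, choose $(c,\mu)$ with $|\mu|$ maximal, and apply
$\Delta_c^\mu$. This annihilates $q_\emptyset$ and the $q_W$ for which $W$ begins
with colour $\bar c$, as these functions are $V_c$-invariant. By
\eqref{eq:triangular} and maximality, it also annihilates the terms whose word
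begins with $(c,\nu)$, $\nu\ne\mu$. What remains is
$$\mu!\sum_{W\text{ begins with }(c,\mu)}\lambda_Wq_{W'}=0.$$
The words $W'$ in this sum are distinct, so this is a nontrivial relation whose
longest word is shorter. This contradiction proves the claim. In view of
\eqref{eq:dim}, the functions $q_W$ with $W\in\calW_m$ form a basis of $\calP_m$.

\smallskip
{\em Step 4. The shears.} Let $K$ be the $p$-group of permutations of $\Omega$
generated by the two actions, and let $\rho:\Gamma\to K$ be the homomorphism with
$\rho(g^{(c)})=\sigma_c(g)$. Put $m:=\#K$. A $p$-group acting linearly on a
nonzero finite vector space over $\Fp$ fixes a nonzero vector. Hence, in a
suitable basis of the $m$-dimensional space of functions $K\to\Fp$, all left
translations are upper triangular with diagonal entries $1$. It follows that
\begin{equation}\label{eq:unipotent}
f\circ\rho\in\calP_m\quad\text{for every }f:K\to\Fp.
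\end{equation}

Let $\calW_m^c$ be the set of words in $\calW_m$ beginning with colour $c$. Put
$A_0:=\Fp^{\calW_m^2}$ and $B_0:=\Fp^{\calW_m^1}$, and define
$Z:\Gamma\to A_0\times B_0$ by
$$ Z(\alpha):=\Big(\big(z_W(\alpha)\big)_{W\in\calW_m^2},\
\big(z_W(\alpha)\big)_{W\in\calW_m^1}\Big).$$
By \eqref{eq:primitive}, replacing $\alpha$ by $g^{(1)}\alpha$ leaves the first
component unchanged and adds $g_{j(W)}q_{W'}(\alpha)$ to the coordinate $W$ of
the second. Here $W'$ is empty or belongs to $\calW_m^2$, so $q_{W'}(\alpha)$ is
a fixed monomial in the coordinates of the first component. The same holds with
the colours interchanged. Thus there is a pair of shears on $A_0\times B_0$ such
that
$$ Z(g^{(c)}\alpha)=\tau_c(g)Z(\alpha),\qquad c=1,2,\ g\in V,\ \alpha\in\Gamma.$$
In particular $S_0:=Z(\Gamma)$ is invariant.

Every $q_W$ with $W\in\calW_m$ is a monomial in the coordinates of $Z$. By Step
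3, every element of $\calP_m$ is therefore a function of $Z$. Applying
\eqref{eq:unipotent} to the indicators of the points of $K$, we find a map
$\Theta:S_0\to K$ with $\rho=\Theta\circ Z$. It satisfies
$\Theta(\tau_c(g)(a,b))=\sigma_c(g)\Theta(a,b)$.

Finally, identify $\Omega$ with a subset of a finite vector space $Y$ over
$\Fp$. Put $A:=A_0\times Y$ and $B:=B_0\times Y$, and extend the shears so that
they neither depend on nor change the two coordinates in $Y$. Define
$$ S:=\big\{((a,\omega),(b,\omega)):\ (a,b)\in S_0,\ \omega\in\Omega\big\},\qquad
\pi((a,\omega),(b,\omega)):=\Theta(a,b)\omega.$$
Then $S$ is invariant and $\pi$ intertwines the actions. Since each
$\Theta(a,b)$ is a permutation of $\Omega$, every fibre of $\pi$ has $\#S_0$
elements.
\end{proof}

It remains to observe that the two shears are diagonalized by the two partial
Fourier transforms, and that these differ by a full Fourier transform.

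\begin{proof}[Proof of Proposition \ref{prop:finite}]
Take $\Omega$, $\phi_j$ and $\psi_k$ from Lemma \ref{lem:approx}, and apply Lemma
\ref{lem:shear} to $\Omega$. For $f\in L^2(\Omega)$ let $\tilde f$ be equal to
$(\#S)^{-1/2}f\circ\pi$ on $S$ and to $0$ elsewhere. Then $f\mapsto\tilde f$ is a
linear isometry into $\ell^2(A\times B)$. Since $S$ and its complement are
invariant, \eqref{eq:eigen} gives
\begin{equation}\label{eq:eigen2}
\begin{aligned}
\tilde\phi_j(a,\,b+h_1(a)g)&=\chi_j(g)\tilde\phi_j(a,b),\\
\tilde\psi_k(a+h_2(b)g,\,b)&=\chi_k(g)\tilde\psi_k(a,b)
\end{aligned}
\end{equation}
for all $(a,b)\in A\times B$ and $g\in V$. Consider the unitary operators
\begin{align*}
\F_Bf(a,\eta)&:=(\#B)^{-1/2}\sum_{b\in B}f(a,b)\overline{\eta(b)},
&&(a,\eta)\in A\times\wh B,\\
\F_Af(\xi,b)&:=(\#A)^{-1/2}\sum_{a\in A}f(a,b)\overline{\xi(a)},
&&(\xi,b)\in\wh A\times B.
\end{align*}
The first identity in \eqref{eq:eigen2} implies
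$$\big(\eta(h_1(a)g)-\chi_j(g)\big)\,\F_B\tilde\phi_j(a,\eta)=0,\qquad g\in V.$$
So $\F_B\tilde\phi_j$ is supported in $\{(a,\eta):\eta\circ h_1(a)=\chi_j\}$, and
these sets are disjoint because the $\chi_j$ are distinct. In the same way, the
functions $\F_A\tilde\psi_k$ are supported in the disjoint sets
$\{(\xi,b):\xi\circ h_2(b)=\chi_k\}$.

The group $G:=A\times\wh B$ is isomorphic to $\Fp^N$ for some $N$, and its dual
is $\wh A\times B$. By Fourier inversion on $B$, the Fourier transform of the
function $\F_Bf$ on $G$ is $(\xi,b)\mapsto\F_Af(\xi,-b)$. Hence the unit vectors
$\F_B\tilde\phi_j\in\ell^2(G)$ are disjoint, and the unit vectors
$\F_B\tilde\psi_k\in\ell^2(G)$ have disjoint Fourier transforms. They satisfy
\eqref{eq:close} because $f\mapsto\F_B\tilde f$ is a linear isometry.
\end{proof}

\section{Results for general groups}\label{sec:general}

To pass to an arbitrary infinite group we plant a copy of $\Fp^N$ in it. The
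device is a standard one in the transference of Fourier type, cf.\ \cite{HP,PW}.
We give the details in the form needed here.

\begin{lemma}\label{lem:transfer}
Let $G$ be an infinite locally compact abelian group. There is a prime $p$ with
the following property. For all $N\ge1$ and $\delta>0$ there exist linear
isometries $J,J':\ell^2(\Fp^N)\to L^2(G)$ with $\n J-J'\n<\delta$ such that
\begin{enumerate}
\item $J$ maps disjoint functions to disjoint functions;
\item $J'$ maps functions with disjoint Fourier transforms to functions with
disjoint Fourier transforms.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\lambda_xu:=u(\cdot-x)$, so that
$\wh{\lambda_xu}(\xi)=\overline{\xi(x)}\,\wh u(\xi)$. Given finitely many
distinct points of $G$, there is a unit vector $u\in L^2(G)$ whose translates by
these points are disjoint: take the normalized indicator of a small compact
neighbourhood of $0$.

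Suppose first that the orders of the elements of $G$ are bounded, so that
$mG=0$ for some $m\ge2$. Multiplication by $m$ is a composition of
multiplications by primes, and its kernel is infinite. Hence $\{x\in G:px=0\}$ is
infinite for some prime $p$. For every $N$ we may thus regard $\Fp^N$ as a
subgroup of $G$. Choose $u$ with disjoint translates by this subgroup, and put
$$ Jf=J'f:=\sum_{x\in\Fp^N}f(x)\lambda_xu.$$
This is an isometry satisfying (1). Property (2) follows from the identity
$\wh{Jf}(\xi)=p^{N/2}\wh f(\xi|_{\Fp^N})\,\wh u(\xi)$.

In the remaining case we take $p=2$. Let $Q>4N$ be an even integer. Choose
$x\in G$ of order at least $Q^N$, possibly infinite, and a unit vector $u$ such
that the functions $\lambda_{kx}u$, $0\le k<Q^N$, are disjoint. Expand
$k=\sum_{i=0}^{N-1}k_iQ^i$ in base $Q$, let $\bar k\in{\mathbb F}_2^N$ be the
vector of digits modulo $2$, and put
$$ Jf:=\Big(\frac2Q\Big)^{N/2}\sum_{k=0}^{Q^N-1}f(\bar k)\lambda_{kx}u.$$
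Again $J$ is an isometry satisfying (1).

For $s\in\{-1,1\}^N$ let $f_s(y):=2^{-N/2}\prod_is_i^{y_i}$. These normalized
characters form an orthonormal basis of $\ell^2({\mathbb F}_2^N)$. Put
$v_s:=Jf_s$. In the difference $\lambda_{Q^ix}v_s-s_iv_s$, the terms of the first
sum with $k_i\le Q-2$ cancel the terms of the second with $k_i\ge1$. Two vectors
of norm $Q^{-1/2}$ are left, so
$$\n\lambda_{Q^ix}v_s-s_iv_s\n_2\le2Q^{-1/2},\qquad i=0,\dots,N-1.$$
The sets
$$Y_s:=\{\xi\in\wh G:\ s_i\operatorname{Re}\xi(Q^ix)>0\text{ for }i=0,\dots,N-1\}$$
are disjoint, and for $\xi\notin Y_s$ we have $|\overline{\xi(Q^ix)}-s_i|\ge1$
for some $i$. By Plancherel's theorem,
$$\int_{\wh G\setminus Y_s}|\wh{v_s}(\xi)|^2\,d\xi\le\frac{4N}Q<1.$$
Let $J'f_s$ be the unit vector whose Fourier transform is a positive multiple of
$\one_{Y_s}\wh{v_s}$, and extend $J'$ linearly. Then $J'$ is an isometry
satisfying (2), and $\n J-J'\n\to0$ as $Q\to\infty$ with $N$ fixed.
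\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Let $p$ be the prime given by Lemma \ref{lem:transfer}. Proposition
\ref{prop:finite}, applied with $\e/2$, provides $N$ and functions
$\phi_j,\psi_k\in\ell^2(\Fp^N)$. Take $J$ and $J'$ for this $N$ and
$\delta=\e/2$. The unit vectors $J\phi_j$ are disjoint, the unit vectors
$J'\psi_k$ have disjoint Fourier transforms, and
$$\Big\n J\phi_j-\sum_{k=1}^nu_{jk}J'\psi_k\Big\n_2
\le\n J-J'\n+\Big\n\phi_j-\sum_{k=1}^nu_{jk}\psi_k\Big\n_2<\e.$$
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\varphi_G(T)<\infty$. Combining Theorem \ref{thm:scalar} with Lemma
\ref{lem:test} and letting $\e\to0$, we obtain \eqref{eq:criterion} with
$C=\varphi_G(T)$ for every unitary matrix. Hence $\gamma_2(T)\le\varphi_G(T)$.
The opposite inequality is \eqref{eq:easy}.
\end{proof}

Since $\gamma_2(I_E)$ is the Banach--Mazur distance from $E$ to a Hilbert space,
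Kwapie\'n's theorem now takes an exact form.

\begin{corollary}\label{cor:BM}
Let $E\ne\{0\}$ be a Banach space and let $G$ be an infinite locally compact
abelian group. The norm of the Fourier transform from $L^2(G;E)$ to
$L^2(\wh G;E)$ equals the Banach--Mazur distance from $E$ to a Hilbert space.
\end{corollary}

We close with the application to scalar series. Let $r_n$ be the least constant
such that
\begin{equation}\label{eq:MR}
\Big\n\max_{1\le m\le n}\Big|\sum_{j=1}^mf_j\Big|\,\Big\n_2
\le r_n\Big(\sum_{j=1}^n\n f_j\n_2^2\Big)^{\frac12}
\end{equation}
for all pairwise orthogonal complex functions $f_1,\dots,f_n$ on a probability
space. By the Menshov--Rademacher inequality and Menshov's example, $r_n$ is of
order $\log n$; see \cite{KS}. For a compact abelian group $K$, let $r_n(K)$ be
the least constant in \eqref{eq:MR} when the $f_j$ are required to be
trigonometric polynomials on $K$ with pairwise disjoint spectra. The best earlier
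lower bound for $r_n(\T)$ that we know of has order $\sqrt{\log n}$ and is due to
Karagulyan \cite{Ka}.

\begin{corollary}\label{cor:MR}
For every infinite compact abelian group $K$ and every $n\ge1$ we have
$r_n(K)=r_n$. In particular, the factor $\log n$ is needed in \eqref{eq:MR} for
trigonometric polynomials, and for Walsh polynomials, with disjoint spectra.
\end{corollary}

\begin{proof}
Clearly $r_n(K)\le r_n$. Let $G:=\wh K$, and let
$\Sigma:\ell^1_n\to\ell^\infty_n$ be the summation operator,
$(\Sigma x)_m:=\sum_{j\le m}x_j$. By Theorem \ref{thm:main} it suffices to prove
that $r_n\le\gamma_2(\Sigma)$ and $\varphi_G(\Sigma)\le r_n(K)$.

If $\Sigma=T_2T_1$ is a factorization through a Hilbert space $\calH$, then
pointwise
$$\max_m\Big|\sum_{j\le m}f_j\Big|\le\n T_2\n\,\Big\n\sum_{j=1}^nf_j\,T_1e_j\Big\n_\calH,$$
where the $e_j$ are the unit vectors of $\ell^1_n$. For orthogonal $f_j$, the
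$L^2$-norm of the right-hand side is at most
$\n T_2\n\,\n T_1\n(\sum_j\n f_j\n_2^2)^{1/2}$. This gives the first inequality.

For the second, note that $G$ is discrete, so it is enough to consider finitely
supported $f:G\to\ell^1_n$. Each value $f(x)$ is a convex combination of vectors
$ce_j$ with $|c|=\n f(x)\n_{\ell^1_n}$. Hence $f$ is a convex combination of
functions $f'=\sum_j\phi_j\otimes e_j$, where the $\phi_j$ are disjoint and
finitely supported and $\sum_j\n\phi_j\n_2^2=\n f\n_{L^2(G;\ell^1_n)}^2$. The
$\wh{\phi_j}$ are trigonometric polynomials on $K$ with disjoint spectra, and
therefore
$$\n\Sigma\wh{f'}\n_{L^2(K;\ell^\infty_n)}
=\Big\n\max_m\Big|\sum_{j\le m}\wh{\phi_j}\Big|\,\Big\n_2
\le r_n(K)\n f\n_{L^2(G;\ell^1_n)}.$$
By convexity the same bound holds for $f$.
\end{proof}

\begin{remark}
Our construction gives no useful bound on the number $N$ in Proposition
\ref{prop:finite}, nor on the sizes of the spectra in Corollary \ref{cor:MR}. In
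particular, it does not determine the best constant in \eqref{eq:MR} when each
$f_j$ is a multiple of a single character.
\end{remark}

\end{document}
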